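# The inverse spectral problem for periodic matrix Schrödinger and Dirac operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Floquet determinants of Schrödinger operators with periodic Hermitian or real symmetric $N\times N$ potentials, for every $N$. This determines all possible Lyapunov functions and their Riemann surfaces. The conditions are a real-zero property and asymptotics along one ray. We prove the same for Dirac systems of every signature, including the Manakov system. We also show that the isospectral set of a generic matrix Hill potential, modulo constant unitary conjugation, is the torus of characters of one half of its spectral curve.

## 1. Introduction

Let $V$ be a 1-periodic Hermitian $N\times N$ potential with Fourier coefficients $\hat V_m$. Let $M(\lambda)$ be the shift $\psi\mapsto\psi(\cdot+1)$ on the solutions of
$$-\psi''+V\psi=\lambda\psi .$$
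The *Floquet determinant* is $D_V(\tau,\lambda)=\det(\tau-M(\lambda))$. Its roots $\tau_j(\lambda)$ are the multipliers. For real $V$, the numbers $\frac12(\tau_j+\tau_j^{-1})$ are the branches of the Lyapunov function.

Function spaces of potentials are over $\mathbb R/\mathbb Z$. We allow $V=\hat V_0+\xi'\in H^{-1}$ with $\xi\in L^2$. The equation is then, as usual, a system with integrable coefficients for $(\psi,\psi'-\xi\psi)$.

The inverse problem asks which functions occur as $D_V$, and which potentials share a given $D_V$.

### Previous results

For $N=1$, Marchenko and Ostrovskii [MO] answered the first question. McKean and Trubowitz [MT] showed that the isospectral sets are tori. The characterization was extended to $2\times2$ Dirac operators by Misyura [Mi] and to scalar $H^{-1}$ potentials by Korotyaev [K1].

For matrices, the Lyapunov function was constructed by Badanin, Brüning and Korotyaev [BBK] for $N=2$. Chelkak and Korotyaev [CK1] treated all $N$ and proved trace formulas. The known inverse results include:

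- Borg and Hochstadt type theorems, and special finite-band families [CGHL, BGMS, GS];
- compactness of isospectral sets, and local results using the full monodromy matrix [C1, C2];
- a characterization of spectral data on a finite interval [CK2].

Schmidt [S] described isospectral sets of smooth first-order systems whose leading coefficient has distinct eigenvalues. That hypothesis excludes the multichannel operators treated here. Reviewing the matrix inverse problem in December 2024, Korotyaev wrote that "there are no results about periodic case" [K2].

### New results

A *monic polynomial* means $\tau^n+c_1\tau^{n-1}+\dots+c_n$, where the $c_j$ are entire functions of the spectral parameter. No growth or symmetry is assumed.

**Theorem 1.** A monic polynomial $D(\tau,\lambda)$ of degree $2N$ equals $D_V$ for some Hermitian $V\in L^2$ if and only if the following hold.

- **(H1)** $D(\tau,\lambda)\ne0$ whenever $|\tau|=1$ and $\lambda\notin\mathbb R$.
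- **(H2)** As $y\to+\infty$, $N$ roots of $D(\cdot,-y^2)$ are $e^{y}(1+o(1))$ and $N$ are $e^{-y}(1+o(1))$.
- **(H3)** $\gamma(y):=\sum_j\log^+|\tau_j(-y^2)|=Ny+a/y+O(y^{-3})$ for some constant $a$.

For Hermitian $V\in H^{-1}$ the same holds with (H3) replaced by

- **(H3′)** $\gamma(y)=Ny+O(1/y)$.

In both cases $V$ can be chosen real symmetric if and only if also $D(\tau,\lambda)=\tau^{2N}D(1/\tau,\lambda)$.

Taking $D=\prod_\pm\big(\tau^2-2(\mu_1\pm\sqrt\rho)\tau+1\big)$ gives the answer in the setting of [BBK].

**Corollary.** Let $\mu_1,\rho$ be entire. Then $\mu_1\pm\sqrt\rho$ is the Lyapunov function of a real symmetric $2\times2$ potential in $L^2$ if and only if $(\mu_1-s)^2-\rho$ has only real zeros for every $s\in[-1,1]$, and for some $a$
$$2\mu_1(-y^2)=e^y(1+o(1)),\qquad 4(\mu_1^2-\rho)(-y^2)=e^{2y+a/y+O(y^{-3})}.$$

Next let $n=n_++n_-$ and let $q\in L^2$ be an $n_+\times n_-$ matrix function. Write $D_q(\tau,z)$ for the Floquet determinant of
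$$-i\begin{pmatrix}I_{n_+}&0\\0&-I_{n_-}\end{pmatrix}f'+\begin{pmatrix}0&q\\q^*&0\end{pmatrix}f=zf. \tag{1}$$
The Manakov system is the case $(n_+,n_-)=(1,2)$.

**Theorem 2.** A monic polynomial $D(\tau,z)$ of degree $n$ equals $D_q$ for some $q\in L^2$ if and only if the following hold.

- **(D1)** $D(\tau,z)\neq0$ whenever $|\tau|=1$ and $z\notin\mathbb R$.
- **(D2)** As $y\to+\infty$, $n_\pm$ roots of $D(\cdot,iy)$ are $e^{\mp y}(1+o(1))$.
- **(D3)** $\sum_j\big|\log|\tau_j(iy)|\big|=ny+O(1/y)$.

For the second question, fix a Hermitian $V_*\in L^2$ and put
$$D=D_{V_*},\qquad \operatorname{Iso}=\{V=V^*\in L^2:D_V=D\},\qquad R_+=\{(\tau,\lambda):D=0,\ |\tau|<1\}.$$
Call $V_*$ *regular* if its mean has simple eigenvalues and $\nabla D\ne0$ on $R_+$. Every scalar potential is regular.

**Theorem 3.** Regular potentials form a residual set, both among Hermitian and among real symmetric $L^2$ potentials. If $V_*$ is regular, there is a canonical homeomorphism
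$$\operatorname{Iso}/U(N)\longrightarrow \operatorname{Hom}\big(H_1(R_+,\mathbb Z),S^1\big),\qquad V\mapsto\alpha_V,$$
where $U(N)$ acts by constant conjugation. Moreover:

1. Translation is a linear flow: $\alpha_{V(\cdot+s)}(\mathfrak c)=\alpha_V(\mathfrak c)\exp\big(-s\oint_{\mathfrak c}d\tau/\tau\big)$.
2. If $V_*$ is real, the classes containing real potentials form the subgroup $\{\alpha:\alpha(\mathfrak c+\bar{\mathfrak c})=1\text{ for all }\mathfrak c\}$. The bar is induced by $(\tau,\lambda)\mapsto(\bar\tau,\bar\lambda)$.

The first homology of an open surface is free abelian, so the target is a torus of finite or countable dimension. Theorems 1 and 2 need no genericity assumption. We do not describe the isospectral sets of non-regular potentials.

### Method and sources

Write $\tau=e^{ik}$. From a Hardy space on the curve $D=0$ we construct a self-adjoint pencil $Z+k\Gamma$ whose spectrum is that curve. The symmetry $k\mapsto k+2\pi$ and the asymptotics then force $Z$ to be a differential operator.

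This is a transcendental, equivariant analogue of the Helton–Vinnikov theorem [HV], and was suggested by the factorization approach to that theorem in [GKVW]. The use of characters follows the scalar theory of Sodin and Yuditskii [SY]. The Riccati, Miura and binary Darboux transformations are classical; see [MS] for the last.

## 2. Necessity and regularity

Conditions (H1) and (D1) are necessary because a solution with a unimodular multiplier is an eigenfunction of a symmetric boundary problem.

Let $V\in H^{-1}$ be Hermitian, and use Hilbert–Schmidt norms on matrices. We solve the periodic Riccati equation
$$w'+2yw+w^2=V. \tag{2}$$
Put $w_0=(\partial+2y)^{-1}V$. As $y\to\infty$,
$$\|w_0\|_2^2=\sum_m\frac{|\hat V_m|^2}{4(\pi^2m^2+y^2)}\to0,\qquad \|(\partial+2y)^{-1}\|_{L^1\to L^2}=O(y^{-1/2}).$$
So $w\mapsto w_0-(\partial+2y)^{-1}w^2$ is a contraction on the Hermitian functions with $\|w\|_2\le2\|w_0\|_2$. Its fixed point satisfies $\|w\|_2=(1+o(1))\|w_0\|_2$.

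The solutions of $\psi'=(y+w)\psi$ solve the Schrödinger equation at $\lambda=-y^2$. They give $N$ multipliers $e^y(1+o(1))$, with product $\exp(Ny+\int_0^1\operatorname{tr}w)$. Replacing $y$ by $-y$ gives the other $N$ multipliers and proves (H2). Integrating the trace of (2) gives
$$\gamma(y)=Ny+\frac{\operatorname{tr}\hat V_0}{2y}-\frac{1+o(1)}{8y}\sum_m\frac{|\hat V_m|^2}{\pi^2m^2+y^2}. \tag{3}$$
Thus (H3′) holds. By monotone convergence, **(H3) holds if and only if $V\in L^2$.**

If $V\in L^2$, then $\|w\|_2=O(1/y)$, and the monodromy of $\psi'=(y+w)\psi$ is $e^y\big(I+\hat V_0/(2y)+O(y^{-2})\big)$. Together with (3), this recovers the known fact that $D_V$ determines $\|V\|_2$ and the eigenvalues of $\hat V_0$.

For (1) at $z=iy$, the substitution $f_1=wf_2$ leads to
$$w'+2yw=-iq-iwq^*w,\qquad f_2'=(y+iq^*w)f_2 .$$
Since $\|(\partial+2y)^{-1}\|_{L^2\to L^\infty}=O(y^{-1/2})$, contraction gives a periodic solution with $\|w\|_\infty\le1$. The equation then gives $\|w\|_2=O(1/y)$. So $n_-$ multipliers are $e^{y+O(1/y)}$. Exchanging the two components shows that the other $n_+$ are $e^{-y+O(1/y)}$. This proves (D2) and (D3).

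## 3. Consequences of the conditions

Factor $D$ over the field of meromorphic functions. Its monic factors have locally bounded roots, hence entire coefficients.

**Lemma 4.** Assume (D1) and (D2), or (H1) and (H2). The roots of each monic factor of $D$ never vanish. Its roots at $\bar z$ are the numbers $1/\overline{\tau_j(z)}$, where $\tau_j(z)$ are its roots at $z$.

*Proof.* It suffices to treat an irreducible factor $D_1$, of degree $d$. Its Riemann surface is connected, and $\tau$ is nonconstant on it by the asymptotics.

If $|\tau|$ never equalled 1, then $\tau$ or $1/\tau$ would be bounded. Liouville's theorem, applied to the symmetric functions of its branches, would make it constant. So $|\tau|=1$ along some arc, and $z$ is real there.

The polynomial $D_1^\sharp=\tau^d\,\overline{D_1(1/\bar\tau,\bar z)}$ vanishes on this arc, hence on the whole surface. Therefore $D_1^\sharp=c(z)D_1$ with $c$ entire. Setting $\tau=0$ gives $1=c(z)D_1(0,z)$. Both claims follow. ∎

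Put $F(k,z)=D(e^{ik},z)$. Zeros are counted with multiplicity.

**Lemma 5.** Assume (D1)–(D3). If $F(k,z)=0$, then
$$0\le|\operatorname{Im}k|-|\operatorname{Im}z|\le \frac{C}{1+|\operatorname{Im}z|}. \tag{4}$$
The coefficients of $D$ are $O(e^{n|\operatorname{Im}z|})$. The function $F(k,\cdot)$ has at most $C(1+|k|+r)$ zeros in $|z|\le r$.

*Proof.* For $z\in\mathbb C_+$, exactly $n_+$ roots lie inside the unit circle and $n_-$ lie outside. Each group is the set of roots of a polynomial with holomorphic coefficients. Hence $u(z)=\min_j|\log|\tau_j(z)||$ is positive and superharmonic in $\mathbb C_+$.

The subharmonic function $\operatorname{Im}z-u$ is at most $|z|$, nonpositive on $\mathbb R$, and bounded on $i\mathbb R_+$. Apply Phragmén–Lindelöf in the two quadrants and then in $\mathbb C_+$. This gives $u\ge\operatorname{Im}z$. With Lemma 4, the lower bound in (4) follows.

Now consider
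$$h(z)=\sum_j\big(|\log|\tau_j(z)||-|\operatorname{Im}z|\big)=h(\bar z).$$
It is nonnegative and harmonic in $\mathbb C_+$, and $h(iy)=O(1/y)$. So it is the Poisson integral of a finite measure. Hence $h\le C/|\operatorname{Im}z|$, and the integrals of $h$ over horizontal lines are bounded. Since $h+n|\operatorname{Im}z|$ is subharmonic in $\mathbb C$, averaging over unit discs shows that $h$ is bounded. This proves (4) and the bound on the coefficients.

At $z_0=i(|\operatorname{Im}k|+1)$, (4) gives $|e^{ik}-\tau_j(z_0)|\ge|e^{ik}|/2$ for every $j$. Jensen's formula centred at $z_0$ gives the count of zeros. ∎

## 4. Construction of the operator

**Proposition 6.** If $D$ satisfies (D1)–(D3), then $D=D_q$ for some $q\in L^2$. Furthermore:

- **(a)** If $D$ is even in $z$, then $n_+=n_-$ and one can take $q=iv$ with $v$ Hermitian.
- **(b)** If in addition the roots, with multiplicity, are invariant under $\tau\mapsto1/\tau$, one can take $v$ real.

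In case (a), the equality $n_+=n_-$ follows from Lemma 4 at $z=iy$.

Write $D=\prod_rD_r^{\,r}$ with the $D_r$ square-free and coprime. Each $D_r$ satisfies (D1)–(D3) with its own $n_\pm$, because every term of $h$ is nonnegative. By uniqueness of this decomposition, each $D_r$ inherits the symmetries in (a) and (b). Direct sums multiply determinants, so **we may assume that $D$ is square-free**.

Then the analytic set $\{F=F_z=0\}$ is discrete. Indeed, on a curve contained in it we would have $F_k\,dk=0$. The coordinate $k$ cannot be constant there, since $F(k,\cdot)\not\equiv0$. But $F=F_k=0$ confines $z$ to the zeros of the discriminant of $D$, and hence confines $(k,z)$ to a discrete set. So $F(k,\cdot)$ has simple zeros for all but countably many $k$.

### Step 1. A Hardy space on the curve

Define a measure $\mu$ on $\mathbb R^2$ by
$$\int f\,d\mu=\int_{\mathbb R}\ \sum_{z:F(k,z)=0}f(k,z)\,dk.$$
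It is tempered by Lemma 5. On $L^2(\mu)$ let $T_x$ and $W_t$ be multiplication by $e^{ixk}$ and $e^{itz}$. Let $\mathcal A$ consist of the functions
$$f(k,z)=\iint\varphi(x,t)e^{i(xk+tz)}\,dx\,dt,\qquad\varphi\in C_c^\infty(\{x>|t|\}),$$
and let $\mathcal H$ be its closure in $L^2(\mu)$. Translating $\varphi$ gives
$$T_xW_t\mathcal H\subset\mathcal H\qquad(x\ge|t|). \tag{5}$$
The union of the spaces $T_x\mathcal H$ contains the Fourier transforms of all test functions, so it is dense. We claim that
$$\bigcap_xT_x\mathcal H=\{0\}. \tag{6}$$

Put $S_f(k)=\sum_{F(k,z)=0}|f(k,z)|^2$. For $f\in\mathcal A$, integration by parts gives $|f|\le C_l(1+|k|+|z|)^{-l}$ for every $l$ on the set $|\operatorname{Im}z|\le\operatorname{Im}k$. By Lemma 5, $S_f$ is bounded and continuous on $\overline{\mathbb C}_+$.

It is also subharmonic in $\mathbb C_+$. Indeed, it is the uniform limit as $\varepsilon\to0$ of the sums $\sum(|f|^2-\varepsilon)_+$. Locally, each of these sums a subharmonic function over the sheets of a finite branched cover. Therefore
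$$S_f\le\mathcal P[S_f],$$
where $\mathcal P$ denotes the Poisson integral of the values on $\mathbb R$.

Let $g$ belong to the intersection in (6). Choose $g_m\in\mathcal A$ with $T_mg_m\to g$. For $f\in\mathcal A$ and $k\in\mathbb C_+$,
$$S_f(k)^{1/2}\le\mathcal P[S_{f-T_mg_m}](k)^{1/2}+e^{-m\operatorname{Im}k}\,\frac{\|g_m\|}{(\pi\operatorname{Im}k)^{1/2}}.$$
Letting $m\to\infty$ gives $S_f\le\mathcal P[S_{f-g}]$. Integrate over $\operatorname{Im}k=\eta$ and let $\eta\to0$. By Fatou's lemma, $\|f\|\le\|f-g\|$. Letting $f\to g$ proves (6).

We use two standard facts [LP, Chapter II].

- Suppose a closed subspace $\mathcal H$ is invariant under a strongly continuous unitary group $T_x$ for $x\ge0$, and its translates have dense union and trivial intersection. Then the ambient space can be identified with $L^2(\mathbb R;\mathcal E)$, for some Hilbert space $\mathcal E$, so that $T_x=e^{ixk}$ and $\mathcal H=H^2(\mathbb C_+;\mathcal E)$.
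- A contraction that commutes with all $T_x$ and preserves $H^2$ is multiplication by a contractive holomorphic operator function on $\mathbb C_+$.

In particular, a unitary that commutes with all $T_x$ and maps $H^2$ onto itself is a constant. We make this identification for $L^2(\mu)$.

### Step 2. A linear pencil

The operator $W_t$ is multiplication by a unitary function $W_t(k)$. By (5), both $e^{i|t|k}W_t(k)$ and $e^{i|t|k}W_t(k)^*$ extend contractively to $\mathbb C_+$. Hence $W_t(k)$ is entire in $k$, with $\|W_t(k)\|\le e^{|t||\operatorname{Im}k|}$. Bernstein's inequality gives
$$\|\partial_kW_t(k)\|\le|t|,\qquad\|\partial_k^2W_t(k)\|\le t^2\qquad(k\in\mathbb R). \tag{7}$$

By continuity, $t\mapsto W_t(k)$ is a unitary group for every real $k$. It is strongly continuous, by (7) and the strong continuity of $W_t$ on $L^2$. Write $W_t(k)=e^{itZ(k)}$ and $Z=Z(0)$.

Since $\|W_t(k)-W_t(0)\|\le|tk|$, all the $Z(k)$ have the same domain. Let $\Gamma$ be a weak limit point of $\partial_kW_t(0)/(it)$ as $t\to0$. By (7), $W_t(k)=W_t(0)+k\,\partial_kW_t(0)+O(t^2k^2)$. Therefore
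$$Z(k)=Z+k\Gamma,\qquad\Gamma=\Gamma^*,\qquad\|\Gamma\|\le1.$$

Our identification intertwines multiplication by $k$ on the two spaces, so it acts fibrewise. Thus for almost every real $k$, the operator $Z(k)$ is unitarily equivalent to multiplication by $z$ on $\ell^2$ of the zeros of $F(k,\cdot)$.

By Lemma 5 its resolvent is Hilbert–Schmidt. By the resolvent identity, so is that of $Z+k\Gamma$ for every complex $k$. Hadamard factorization gives
$$\operatorname{tr}(Z+k\Gamma-z)^{-2}=-\partial_z^2\log F(k,z)$$
for almost every real $k$. Both sides are holomorphic on $\operatorname{Im}z>|\operatorname{Im}k|$, so they agree there. Now fix $k$, apply Lidskii's theorem, and compare poles in $z$. We obtain:

> **(S)** For every $k\in\mathbb C$, the eigenvalues of $Z+k\Gamma$, with algebraic multiplicity, are the zeros of $F(k,\cdot)$.

The map $f(k,z)\mapsto f(k+2\pi,z)$ is unitary on $L^2(\mu)$ and maps $\mathcal A$ onto itself. Composed with the inverse shift on $L^2(\mathbb R;\mathcal E)$, it commutes with $T_x$ and maps $H^2$ onto itself. So it has the form $f(k)\mapsto Uf(k+2\pi)$ with a constant unitary $U$. It commutes with $W_t$, which gives $U^*Z(k)U=Z(k+2\pi)$. That is,
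$$U\Gamma=\Gamma U,\qquad U^*ZU=Z+2\pi\Gamma. \tag{8}$$

### Step 3. Finding the constant functions

Put $\mathcal E_\pm=\ker(1\mp\Gamma)$. We show that there are $n_\pm$ orthonormal vectors
$$e_j^\pm\in\mathcal E_\pm\cap\operatorname{dom}Z\qquad\text{with}\qquad r_j^\pm:=Ze_j^\pm\perp\mathcal E_\pm. \tag{9}$$

Fix a sign. By (S), the eigenvalues $\zeta$ of $Z-i\eta(1\mp\Gamma)$ are the zeros of $F(\pm i\eta,i\eta+\zeta)$.

For $z\in\mathbb C_+$, take the roots inside the unit circle if the sign is $+$, and those outside if it is $-$. Put $w_j=\tau_j^{\pm1}e^{-iz}$. Then $|w_j|\le1$ by (4). The nonnegative harmonic function $\sum_j\operatorname{Re}(1-w_j)$ tends to $0$ along the imaginary axis by (D2). By Harnack's inequality, $w_j\to1$ uniformly on $|z-i\eta|\le1$ as $\eta\to+\infty$.

On $|\zeta|\le1$, the function $F(\pm i\eta,i\eta+\zeta)$ is a zero-free multiple of $\prod_j(1-w_je^{i\zeta})$, and this product tends to $(1-e^{i\zeta})^{n_\pm}$. By Hurwitz's theorem there are $n_\pm$ eigenvalues $\zeta=o(1)$. By (4) they satisfy $\operatorname{Im}\zeta=O(1/\eta)$.

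Let $E_\eta$ be the sum of their root spaces, and let $A_\eta$ be the restriction of $Z-i\eta(1\mp\Gamma)$ to it. The operator $-\operatorname{Im}A_\eta$ is the compression of $\eta(1\mp\Gamma)\ge0$. Its trace is $O(1/\eta)$, so $\|\operatorname{Im}A_\eta\|=O(1/\eta)$. In an orthonormal basis making $A_\eta$ triangular, its off-diagonal entries are at most $2\|\operatorname{Im}A_\eta\|$. Hence $\|A_\eta\|\to0$.

For a unit vector $e\in E_\eta$ we therefore have
$$\|(1\mp\Gamma)e\|^2\le2\langle(1\mp\Gamma)e,e\rangle=O(\eta^{-2}),\qquad Ze=A_\eta e+i\eta(1\mp\Gamma)e=O(1).$$
Since $Z$ has compact resolvent, orthonormal bases of $E_\eta$ converge in norm along a subsequence, and their images under $Z$ converge weakly. The range of $1\mp\Gamma$ is orthogonal to $\mathcal E_\pm$, so the limits satisfy (9).

### Step 4. Completeness

By (8),
$$ZU^me_j^\pm=\pm2\pi m\,U^me_j^\pm+U^mr_j^\pm,\qquad U^mr_j^\pm\perp\mathcal E_\pm. \tag{10}$$
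Since $Z$ is symmetric, the vectors $U^me_j^\pm$, $m\in\mathbb Z$, are orthonormal. Also $\|ZU^me_j^\pm\|^2\le4\pi^2m^2+C$.

Suppose a unit vector $g$ is orthogonal to all of them. Put
$$B_y=y^2(Z^2+y^2)^{-1},\qquad\Lambda(y)=\log|F(0,iy)F(0,-iy)|-ny.$$
By (D2) and Lemma 4, $\Lambda(y)\to0$. By (S) and Hadamard factorization of $F(0,z)F(0,-z)$,
$$y\Lambda'(y)=2\operatorname{tr}B_y-ny.$$
Apply Jensen's inequality to the spectral measure of $Z^2$ at each vector $U^me_j^\pm$. Using $\sum_m(4\pi^2m^2+s^2)^{-1}=\coth(s/2)/(2s)\ge1/(2s)$, we get
$$\operatorname{tr}B_y\ge\langle B_yg,g\rangle+n\sum_m\frac{y^2}{4\pi^2m^2+C+y^2}\ge1+\frac{ny}2-o(1).$$
Thus $y\Lambda'(y)\ge2-o(1)$, which contradicts $\Lambda\to0$. So the vectors form a basis of $\mathcal E$.

Identify $U^me_j^\pm$ with $e^{2\pi imx}$ times the standard basis vectors of $\mathbb C^{n_+}\oplus\mathbb C^{n_-}$. Then $\mathcal E=L^2(\mathbb R/\mathbb Z;\mathbb C^n)$ and $\Gamma=I_{n_+}\oplus(-I_{n_-})$. By (10),
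$$Z=-i\Gamma\partial+Q$$
on trigonometric polynomials, where $Q\in L^2$ has columns $r_j^\pm$. The diagonal blocks of $Q$ vanish by (9), and $Q$ is Hermitian because $Z$ is symmetric. So this is an operator of the form (1).

Multiplication by $Q$ is infinitesimally bounded relative to $\partial$. Hence this operator is essentially self-adjoint on trigonometric polynomials, and its closure is $Z$. By (S), $D$ and $D_q$ have the same zeros. Both are monic of degree $n$ and $D$ is square-free, so $D=D_q$.

### Step 5. Symmetries

In this representation the span $E^\pm$ of the $e_j^\pm$ consists of the constants in $\mathcal E_\pm$. It therefore has the intrinsic description
$$E^\pm=\{e\in\mathcal E_\pm\cap\operatorname{dom}Z:\ Ze\perp\mathcal E_\pm\}.$$

In case (a), the map $f(k,z)\mapsto f(k,-z)$ is unitary and preserves $\mathcal A$. It gives a constant unitary involution $\sigma$ of $\mathcal E$ that commutes with $U$ and anticommutes with $Z$ and $\Gamma$. So $\sigma E^+=E^-$, and we may choose $e_j^-=\sigma e_j^+$. Then $\sigma$ exchanges the two components, and $\sigma Q\sigma=-Q$ says that $q^*=-q$.

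In case (b), the map $f(k,z)\mapsto\overline{f(-k,-z)}$ is antiunitary, preserves $\mathcal A$, and commutes with $T_x$ and $W_t$. As in Step 2, it has the form $f(k)\mapsto Jf(-k)$ for a constant antiunitary involution $J$, and
$$JZ=-ZJ,\qquad J\Gamma=\Gamma J,\qquad JU=U^{-1}J,\qquad J\sigma=\sigma J.$$
So $JE^+=E^+$, and we may choose $Je_j^+=e_j^+$. Then $J$ is complex conjugation and $\bar Q=-Q$. This proves Proposition 6 and Theorem 2. ∎

### Proof of Theorem 1

Assume (H1), (H2) and (H3′). Choose $c>0$ so that there are no unimodular roots for $\lambda<-c$. By Lemma 4, $\sum_j|\log|\tau_j(-y^2)||=2\gamma(y)$. Hence $D(\tau,z^2-c)$ satisfies (D1)–(D3). By Proposition 6 it equals $D_{iv}$ for some Hermitian $v\in L^2$.

If $(f_1,f_2)$ solves (1) with $q=iv$, then $\psi=f_1+f_2$ and $\chi=f_1-f_2$ satisfy
$$z\psi=-i(\partial+v)\chi,\qquad z\chi=-i(\partial-v)\psi.$$
Therefore $-\psi''+(v'+v^2)\psi=z^2\psi$. For $z\ne0$, the map $f\mapsto\psi$ is a bijection of solution spaces that commutes with the shift. Thus
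$$D=D_V,\qquad V=v'+v^2-c\in H^{-1}.$$
If (H3) holds, then $V\in L^2$ by (3).

If $D(\tau,\lambda)=\tau^{2N}D(1/\tau,\lambda)$, Proposition 6(b) makes $V$ real. Conversely, this identity holds for real $V$ because $M$ is symplectic. The remaining necessity statements were proved in Section 2. ∎

## 5. Proof of Theorem 3

### 5.1. High-energy solutions

**Lemma 7.** Let $V\in L^2$, not necessarily Hermitian, have a Hermitian mean with simple eigenvalues $a_j$ and orthonormal eigenvectors $e_j$. Fix $\delta>0$. For large $z$ with $\operatorname{dist}(z,\pi\mathbb Z)\ge\delta$, there are solutions $e^{ik_jx}u_j(x)$ at $\lambda=z^2$, with $u_j$ periodic and $k_j$ holomorphic in $z$, such that
$$k_j=z-\frac{a_j}{2z}+O(z^{-2}),\qquad u_j=e_j+O(1/z),\qquad u_j'=O(1).$$
The estimates are uniform in $x$ and on bounded sets of potentials with the given mean. The $2N$ multipliers $e^{ik_j(\pm z)}$ are distinct.

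*Proof.* Put $p=-i\partial$ and $k=z\sqrt{1-\beta/z^2}$, with $\beta$ in a fixed large disc. The equation for $u$ is $(p^2+2kp)u=(\beta-V)u$.

Let $K$ be the Fourier multiplier that vanishes at $m=0$ and otherwise equals
$$\frac1{4\pi m(\pi m+k)}=\frac1{4\pi k}\Big(\frac1m-\frac\pi{\pi m+k}\Big).$$
By Cauchy–Schwarz, $K=O(1/z)$ and $\partial K=O(1)$ as operators from $L^2$ to $L^\infty$. The equation is equivalent to
$$u=e+K(\beta-V)u,\qquad\int_0^1(\beta-V)u=0,\qquad e\in\mathbb C^N.$$
The first equation has a unique solution, and for bounded $e$ it satisfies $u=e+O(1/z)$ and $u'=O(1)$. The second becomes $(\beta-\hat V_0+O(1/z))e=0$. Rouché's theorem gives simple roots $\beta=a_j+O(1/z)$, with $e=e_j+O(1/z)$. Distinctness of the multipliers follows from the formula for $k_j$. ∎

Until §5.7, $V_*$ is regular. Adding a constant, we assume that its spectrum lies in $[0,\infty)$, so that Lemma 5 applies to $D(\tau,z^2)$. By Section 2, Lemma 7 applies to every $V\in\operatorname{Iso}$. In particular $D$ is square-free.

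### 5.2. The curve and its Bloch bundle

Let $R$ be the normalization of $\{D=0\}$. It is the union of $R_+$, $R_0=\{|\tau|=1\}$ and $R_-=\{|\tau|>1\}$. The map $(\tau,\lambda)\mapsto(1/\bar\tau,\bar\lambda)$ induces an involution $P\mapsto P^*$ that exchanges $R_+$ and $R_-$.

Near a point of $R_0$, the function $k=-i\log\tau$ is a local coordinate. Indeed, choose a local parameter $s$ with $k-k_0=s^m$. Since $\lambda$ is real whenever $s^m$ is real, it is a power series in $s^m$. The normalization is generically injective, so $m=1$. In this coordinate $*$ is complex conjugation.

Let $\Omega$ be the set of large $z$ with $\operatorname{dist}(z,\pi\mathbb Z)\ge1$, and put $P_j(z)=(e^{ik_j(z)},z^2)$. Lemmas 4 and 7 give $P_j(z)^*=P_j(\bar z)$. Moreover $P_j(z)\in R_+$ exactly when $\operatorname{Im}z>0$. Exhausting $R_+$ by the sets $|\lambda|<\pi^2(m+\frac12)^2$ gives a maximum principle:

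> **(MP)** A subharmonic function on $R_+$ is nonpositive if its upper limits are nonpositive at $R_0$ and at $P_j(z)$ as $z\to\infty$ in $\Omega\cap\mathbb C_+$, for every $j$.

For $V\in\operatorname{Iso}$, the solutions with $\psi(x+1)=\tau\psi(x)$ form a line at all but a discrete set of points of $R$. These lines extend to a holomorphic line bundle $L_V$. A local frame is a nontrivial column of $\operatorname{adj}(\tau-M)$ divided by a power of the local parameter. Give $L_V$ the norm
$$\|\psi\|=\|e^{-ikx}\psi\|_{L^2(0,1)}.$$
For any holomorphic frame, $\log\|\psi\|$ is subharmonic.

Given frames $\psi$ near $P$ and $\phi$ near $P^*$, put
$$b(P)=\int_0^1\phi(x,P^*)^*\psi(x,P)\,dx,\qquad\kappa(P)=\frac{\|\psi(P)\|\,\|\phi(P^*)\|}{|b(P)|}\ge1.$$
The function $b$ is holomorphic, and $\kappa$ does not depend on the frames. We have $\kappa=1$ on $R_0$. By Lemma 7, $\kappa(P_j(z))\to1$ as $z\to\infty$.

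The Wronskian $\ell(f)=\phi^*f'-\phi'^*f$ is a nonzero left eigenvector of $M(\lambda)$ with eigenvalue $\tau$. Differentiate the equation for $\psi$ with respect to $P$ and apply Green's formula on $[0,1]$. This gives $\ell(\psi)\,dk=ib\,d\lambda$. So the eigenprojection $\Pi(P)$ of $M$ satisfies
$$\Pi\,d\lambda=\operatorname{adj}(\tau-M)\,\frac{d\lambda}{D_\tau}=(\psi\otimes\ell)\,\frac{dk}{ib}. \tag{11}$$

On $R_\pm$ we have $\nabla D\neq0$. Hence the form $d\lambda/D_\tau=-d\tau/D_\lambda$ is holomorphic and zero-free there. The adjugate is also nonzero there, since $dD=\operatorname{tr}\big(\operatorname{adj}(\tau-M)\,d(\tau-M)\big)$. On $R_0$ neither $dk$ nor $b$ vanishes. Consequently
$$dk/b\ \text{ is holomorphic and zero-free everywhere on }R. \tag{12}$$

### 5.3. The character

Let $G$ be the Green function of $R_+$, taken to be zero between different components. It exists because $\tau$ is bounded and nonconstant on each component. We use repeatedly that a subharmonic function majorized by a Green potential is nonpositive.

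Define
$$g=\sum_{dk(P)=0}G(\cdot,P),$$
summing over $R_+$ with multiplicity. This function depends only on $D$.

**Lemma 8.** The series converges off its poles, $g\to0$ at $R_0$, and $g(P_j(z))=O(\log|z|)$ in $\Omega\cap\mathbb C_+$.

*Proof.* On $R_+$ the zeros of $dk$ are those of $D_\lambda$. By Lemma 5 and Cauchy's estimate, $\tau^{2N}D_\lambda$ is bounded on $R_+$. Hence
$$g\le C-\log|\tau^{2N}D_\lambda|,$$
and the series converges. Near a point of $R_0$ its terms are nonnegative, harmonic, and zero on $R_0$. Harnack's inequality for a half-disc shows that $g$ also vanishes there.

At $P_j(z)$ we have $|D_\lambda|=|\tau D_\tau k_j'/(2z)|$, where $k_j'\to1$ by Cauchy's estimate. Lemma 7 bounds the differences of the multipliers from below, and we get
$$g(P_j(z))\le C(\log|z|+\operatorname{Im}z).$$

Fix a large $y_0$. For $\operatorname{Im}z>y_0$, the nonnegative harmonic function $g(P_j(z))$ equals $c_j(\operatorname{Im}z-y_0)$ plus the Poisson integral of its boundary values. That integral is $O(\log|z|)$. The first term, extended by zero to the rest of $R_+$, is a nonnegative subharmonic minorant of $g$. So $c_j=0$. ∎

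**Lemma 9.** On $R_+$, the bundle $L_V$ has a multivalued zero-free holomorphic section $\psi_V$ whose norm is single-valued and satisfies
$$e^{-g}\le\|\psi_V\|\le1. \tag{13}$$
It is unique up to a unimodular constant on each component.

*Proof.* Put $s=\log\kappa-g$. By (12), locally
$$s=\log\|\psi(P)\|+\log\|\phi(P^*)\|+\text{a harmonic function}.$$
So $s$ is subharmonic. From (MP) and $\kappa\ge1$ we get $-g\le s\le0$.

The measure $\nu=\frac1{2\pi}\Delta\log\|\psi\|\ge0$ is independent of the frame and is dominated by the Riesz measure of $s$. Its Green potential therefore satisfies $G\nu\le-s\le g$.

Locally choose a holomorphic $f$ with $\operatorname{Re}f=\log\|\psi\|+G\nu$, and set $\psi_V=e^{-f}\psi$. Then $\|\psi_V\|=e^{-G\nu}$, which gives (13).

If $\theta$ is the ratio of two such sections, then $\pm\log|\theta|$ are harmonic and at most $g$. So $|\theta|=1$. ∎

Continuation along a cycle $\mathfrak c$ multiplies $\psi_V$ by a unimodular constant. This defines $\alpha_V(\mathfrak c)$. It is unchanged by constant unitary conjugation of $V$.

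### 5.4. Compactness and continuity

The set $\operatorname{Iso}$ lies on a sphere of $L^2$ by (3). It is weakly closed, because $M(\lambda)$ is weakly continuous in $V$ on bounded sets. Hence it is compact in norm (compare [C1]).

Let $V_m\to V$ in $\operatorname{Iso}$. Near any point of $R_+$, a nonzero column of the adjugate gives frames of $L_{V_m}$ converging to a frame of $L_V$. By (13) and Montel's theorem, every subsequence of $\psi_{V_m}$ has a further subsequence converging on the universal cover of each component.

The limit satisfies (13) and is zero-free by Hurwitz's theorem. By Lemma 9 it is $\psi_V$, up to constants. Thus $\alpha_{V_m}\to\alpha_V$.

### 5.5. Injectivity

Suppose $\alpha_V=\alpha_{\tilde V}$. Then $\psi_V\mapsto\psi_{\tilde V}$ defines an isomorphism $\Theta:L_V\to L_{\tilde V}$ over $R_+$, with $e^{-g}\le\|\Theta\|\le e^g$.

Extend $\Theta$ to $R_-$ by requiring it to preserve the pairing $b$. If $\theta$ represents $\Theta$ in local frames, this means
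$$\theta(P)\,\overline{\theta(P^*)}=b(P)/\tilde b(P).$$
The right side is holomorphic and zero-free by (12). Near $R_0$, normalize the frames so that $b=\tilde b=1$. Then $|\theta|\to1$ at $R_0$, and Schwarz reflection shows that $\Theta$ is holomorphic on all of $R$.

We have $\|\Theta(P)\|\,\|\Theta(P^*)\|=\tilde\kappa/\kappa$. By Lemma 8, $\|\Theta(P_j(z))\|\le|z|^C$ throughout $\Omega$.

Let $Y(\lambda)=\sum_{P\text{ over }\lambda}\Theta(P)\Pi(P)$. It maps solutions for $V$ to solutions for $\tilde V$. Write $Y(x,\lambda)$ for its matrix in terms of Cauchy data at $x$. By (11) and (12), $Y\,d\lambda$ is the trace of a holomorphic 1-form under the finite map $\lambda:R\to\mathbb C$. So $Y(x,\cdot)$ is entire.

Use the coordinates $(\psi(x),\psi'(x)/z)$. By Lemma 7, the Bloch solutions for $V$, divided by $\sqrt2\,e^{ikx}$, form an asymptotically orthonormal basis $(e_j,\pm ie_j)/\sqrt2+o(1)$. The same holds for $\tilde V$. Hence $Y$ is polynomially bounded on the circles $|z|=\pi(m+\frac12)$, so it is a polynomial in $\lambda$.

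At the real points $z=\pi(m+\frac12)$ we have $\|\Theta\|=1$. There the matrix
$$\begin{pmatrix}Y_{11}&zY_{12}\\Y_{21}/z&Y_{22}\end{pmatrix}$$
is asymptotically unitary. Since the blocks $Y_{ij}$ are polynomials in $z^2$, it follows that $Y_{12}=0$, the other blocks are independent of $\lambda$, and $Y_{11}$ is unitary.

Finally,
$$\partial_xY=\begin{pmatrix}0&I\\\tilde V-\lambda&0\end{pmatrix}Y-Y\begin{pmatrix}0&I\\V-\lambda&0\end{pmatrix}.$$
Three of its blocks give $Y_{22}=Y_{11}$, $Y_{11}'=Y_{21}$ and $Y_{22}'=-Y_{21}$. So $Y_{21}=0$ and $Y_{11}$ is constant. The fourth block gives $\tilde VY_{11}=Y_{11}V$, as required.

### 5.6. Surjectivity

For $P_0\in R_+$, let $B_{P_0}$ be the multivalued holomorphic function with $|B_{P_0}|=e^{-G(\cdot,P_0)}$. Let $\beta_{P_0}$ be its character.

**Lemma 10.** For every $V\in\operatorname{Iso}$ and $P_0\in R_+$, there is $\tilde V\in\operatorname{Iso}$ with $\alpha_{\tilde V}=\alpha_V\beta_{P_0}^{-1}$.

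*Proof.* Let $\psi_0\neq0$ be a Bloch solution at $P_0=(\tau_0,\lambda_0)$. It decays exponentially at $+\infty$. Define
$$I(x)=\int_x^\infty|\psi_0|^2,\qquad\chi=\psi_0/I,\qquad\tilde V=V+2(\chi\psi_0^*)'.$$
Then $\tilde V$ is periodic, Hermitian and in $L^2$. For a Bloch solution $\psi$ at $P\in R_+\cup R_0$, put
$$K(x)=\int_x^\infty\psi_0^*\psi,\qquad\mathcal D\psi=\psi-\chi K.$$

Green's formula gives $\psi_0^*\psi'-\psi_0'^*\psi=(\lambda-\bar\lambda_0)K$. Differentiate $I\chi=\psi_0$ twice and use this identity with $\psi=\psi_0$. The result is $\chi''=(\tilde V-\bar\lambda_0)\chi$. Then
$$(\mathcal D\psi)''=(V-\lambda)\psi-\chi''K+2(\chi\psi_0^*)'\psi+(\lambda-\bar\lambda_0)\chi K=(\tilde V-\lambda)\mathcal D\psi.$$
The solution $\mathcal D\psi$ has the same multiplier as $\psi$.

Since $(K/I)'=-\psi_0^*\mathcal D\psi/I$, the kernel of $\mathcal D$ on functions bounded at $+\infty$ is $\mathbb C\psi_0$. So $\mathcal D\psi\ne0$ for $P\ne P_0$. Thus $D_{\tilde V}$ vanishes on $R_+$, and by symmetry on $R$. Since $D$ is square-free, $D_{\tilde V}=D$.

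For a frame $\psi$, the zero of $\mathcal D\psi$ at $P_0$ is simple. Otherwise the derivative of $\psi$ with respect to the local parameter would be a multiple of $\psi_0$. That would force $d\tau=d\lambda=0$ at a nonsingular point of the curve.

Hence $\mathcal D\psi_V=\theta B_{P_0}\psi_{\tilde V}$, where $\theta$ is holomorphic and zero-free, with single-valued modulus. We show that $|\theta|=1$.

The ratio $\|\mathcal D\psi\|/\|\psi\|$ is continuous up to $R_0$ and equals 1 there. Indeed,
$$|\mathcal D\psi|^2=|\psi|^2+(|K|^2/I)',$$
and $|K|^2/I$ is periodic when $|\tau|=1$. The ratio also tends to 1 at $P_j(z)$ as $z\to\infty$, because Lemma 7 and one integration by parts give $e^{-ikx}K(x)\to0$ uniformly on $[0,1]$.

By (13) and (MP), $\pm\log|\theta|\le g+G(\cdot,P_0)$. The right side is a Green potential, so $|\theta|=1$. ∎

The image of $\alpha$ is compact and invariant under multiplication by every $\beta_P^{-1}$. A closed subsemigroup of a compact group is a subgroup. So it suffices to show that the $\beta_P$ generate a dense subgroup. By Pontryagin duality, we must show that a cycle $\mathfrak c$ with $\beta_P(\mathfrak c)=1$ for all $P$ is null-homologous.

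Take $\mathfrak c$ piecewise smooth, and for $P\notin\mathfrak c$ put
$$\omega(P)=\frac1{2\pi}\int_{\mathfrak c}d\arg B_P .$$
This function is continuous and, by hypothesis, integer-valued. So it is constant on each component of $R_+\setminus\mathfrak c$. It jumps across $\mathfrak c$ as a winding number does, since $B_P$ has one simple zero, at $P$. It vanishes near $R_0$, because $G(\cdot,P)\to0$ locally uniformly as $P$ approaches $R_0$.

Every component that is not relatively compact in $R_+$ reaches $R_0$. If $\lambda$ is bounded on the component, this holds because $\lambda:R\to\mathbb C$ is proper. Otherwise the component contains an arc
$$\{P_j(z):|z|=\pi(m+\tfrac12),\ \operatorname{Im}z>0\},$$
whose endpoints lie on $R_0$.

So $\omega$ has compact support. It defines a finite 2-chain with boundary $\mathfrak c$, which proves surjectivity. A continuous bijection from a compact space to a Hausdorff space is a homeomorphism.

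**Statements 1 and 2.** By uniqueness in Lemma 9,
$$\psi_{V(\cdot+s)}(x,P)=e^{-iks}\psi_V(x+s,P),$$
which gives statement 1.

If $V_*$ is real, uniqueness likewise gives $\psi_{\bar V}(x,P)=\overline{\psi_V(x,\bar P)}$. So $\alpha_{\bar V}(\mathfrak c)=\alpha_V(\bar{\mathfrak c})^{-1}$. Thus $\alpha_V$ lies in the stated subgroup exactly when $\bar V=AVA^*$ for some unitary $A$. This holds if $V$ is conjugate to a real potential.

Conversely, suppose it holds, and conjugate $V$ so that $\hat V_0$ is diagonal. Then $A$ is diagonal. If $S$ is a diagonal square root of $A$, then $SVS^*$ is real. This gives statement 2.

### 5.7. Genericity

Work in either the Hermitian or the real symmetric class. Let $\mathcal O_r$ be the set of potentials whose mean has simple eigenvalues and whose curve has no singular point over $|\lambda|\le r$. This set is open. By Baire's theorem it suffices to show that it is dense.

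After a small perturbation and a constant conjugation, we may assume that:

- $\hat V_0=\operatorname{diag}(a_j)$, with $\pi^2,a_1,\dots,a_N$ linearly independent over $\mathbb Q$;
- every entry of every $\hat V_m$ with $m\ne0$ is nonzero.

Put $V_t=\hat V_0+t(V-\hat V_0)$ for complex $|t|<2$. By Lemma 7 there is $r'>r$ such that no $D_{V_t}$ has a multiple root over $|\lambda|=r'$. In particular, every $D_{V_t}$ is square-free.

The singular points over $|\lambda|<r'$ therefore form an analytic set that projects properly to the $t$-disc. By Remmert's proper mapping theorem, its image is discrete or is the whole disc. We show that it omits all small $t\neq0$.

For $t=0$ the curve is the union of the smooth parabolas
$$\xi_{m,j}:=(k+2\pi m)^2+a_j-\lambda=0.$$
Two of them meet only if $m\ne m'$, and then transversally. Three meet only if the three points $(m,\,4\pi^2m^2+a_j)$ are collinear, which rational independence excludes.

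Near a crossing, use $\xi=\xi_{m,j}$ and $\xi'=\xi_{m',j'}$ as coordinates. Take the Schur complement of $(p+k)^2+V_t-\lambda$ onto the two corresponding Fourier modes. The perturbed curve is then given by
$$f=(\xi+t^2c_1)(\xi'+t^2c_2)-t^2(v+tc_3)(\bar v+tc_4)=0.$$
Here $v=(\hat V_{m-m'})_{jj'}\neq0$, and the $c_i$ are holomorphic in $(\xi,\xi',t)$.

At a critical point of $f$ we have $\xi,\xi'=O(t^2)$, so $f=-|v|^2t^2+O(t^3)\neq0$ for small $t\ne0$. Thus the zero set is smooth near each crossing. Since $D_{V_t}$ is square-free, its gradient is nonzero there. Away from the finitely many crossings over $|\lambda|\le r'$, nonsingularity persists by continuity.

The exceptional set of $t$ is therefore discrete, and $V_t\in\mathcal O_r$ for real $t$ arbitrarily close to 1. This completes the proof of Theorem 3. ∎
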